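# Finite asymptotic dimension exceeds cohomological dimension by at most one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\operatorname{asdim}(Y\times\mathbf R)=\operatorname{X\text{-}dim}Y+1$ for every unbounded metric space $Y$ of bounded geometry and finite asymptotic dimension, where $\operatorname{X\text{-}dim}$ is the dimension defined by Roe's coarse cohomology. For a group $\Gamma$ with finite $B\Gamma$ and finite asymptotic dimension we obtain $cd\,\Gamma\le\operatorname{asdim}\Gamma\le cd\,\Gamma+1=\operatorname{asdim}(\Gamma\times\mathbf Z)$. We show that $\operatorname{asdim}=vcd$ for mapping class groups and Coxeter groups. Then for every $d\ge2$ we construct a group with a finite $d$-dimensional classifying space and $\operatorname{asdim}\Gamma=\operatorname{asdim}(\Gamma\times\mathbf Z)=d+1$. Thus the upper bound is optimal, and the asymptotic Morita theorem fails for finitely presented groups.

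## §0 Introduction

Gromov introduced asymptotic dimension as a large scale counterpart of covering dimension [Gr]. Covering dimension, when finite, can be computed cohomologically by the Alexandroff theorem, and it satisfies Morita's formula $\dim(Y\times\mathbf R)=\dim Y+1$. Dranishnikov studied the asymptotic versions of these facts in [Dr]. He showed that the coarse cohomological dimension $\operatorname{X\text{-}dim}Y$ is a lower bound for $\operatorname{asdim}Y$, and that $vcd\,\Gamma\le\operatorname{asdim}\Gamma$ for groups of type VFP. He also built a space of bounded geometry with $\operatorname{X\text{-}dim}Y=1$ and $\operatorname{asdim}Y=\operatorname{asdim}(Y\times\mathbf R)=2$.

Two questions about groups were left open there. *Is $\operatorname{asdim}(\Gamma\times\mathbf Z)=\operatorname{asdim}\Gamma+1$ for finitely generated $\Gamma$? Is $\operatorname{asdim}\Gamma=cd\,\Gamma$ for torsion-free finitely presented $\Gamma$ of finite asymptotic dimension?* We answer both in the negative and find the optimal statements that replace them.

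In §2 and §3 we prove that
$$\operatorname{X\text{-}dim}Y\le\operatorname{asdim}Y\le\operatorname{X\text{-}dim}Y+1=\operatorname{asdim}(Y\times\mathbf R)$$
for every unbounded $Y$ of bounded geometry with $\operatorname{asdim}Y<\infty$. Hence Morita's formula holds for $Y$ exactly when $\operatorname{asdim}Y=\operatorname{X\text{-}dim}Y$. In §4 we get the same relations, with $vcd$ in place of $\operatorname{X\text{-}dim}$, for groups of type VFP. Finiteness of the asymptotic dimension cannot be dropped, even for fundamental groups of closed aspherical manifolds [Sa].

In §5 we show that the larger value occurs for groups with finite $B\Gamma$ in every cohomological dimension $d\ge2$. It cannot occur for $d\le1$, since such groups are free.

The smaller value is taken by CAT(0) groups, automatic groups and Poincaré duality groups, whenever both dimensions are finite (§4). In particular, the mapping class group of a closed orientable surface of genus $g\ge2$ has asymptotic dimension $4g-5$. Finiteness for mapping class groups is due to Bestvina, Bromberg and Fujiwara [BBF]. The best earlier general bound known to us is quadratic in $g$ [BHS], and genus at most two was treated in [BF]. We also obtain $\operatorname{asdim}=vcd$ for all finitely generated Coxeter groups; see [BD2] for earlier estimates. For virtually torsion-free hyperbolic groups this equality follows from [BL] and [BM]. A Morita formula for the asymptotic Assouad–Nagata dimension is proved in [DS2], and another cohomological lower bound for $\operatorname{asdim}$ appears in [Ma].

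We take two ideas from [Dr]: bounded integral cochains control Lipschitz extension problems, and a cochain can be spread out along a line. For the upper bound we first solve the obstruction equation over $\mathbf R$, and then use cohomology with coefficients in $\mathbf R/\mathbf Z$, one degree lower, to make the solution integral. The counterexample uses the Morse theory and the shadows of Bestvina and Brady [BB], together with a semidirect product in the spirit of Davis' reflection trick [Da].

## §1 Preliminaries

A space of bounded geometry is coarsely equivalent to a discrete one. So we assume that for each $r$ the balls $B_r(y)\subset Y$ have uniformly bounded cardinality. Countable groups carry proper left-invariant metrics. We write $N_r(A)$ for the closed $r$-neighborhood of $A$, and put $\mathbf T=\mathbf R/\mathbf Z$.

**Cochains.** Let $P_r=P_r(Y)$ be the Rips complex, whose simplices are the subsets of diameter at most $r$. Let $C^k_r(G)$ be the group of *finitely supported* simplicial $k$-cochains on $P_r$ with values in $G$. We regard a cochain on $P_s$ as a cochain on $P_r$, $r\le s$, by restriction. The support $\operatorname{supp}c\subset Y$ is the set of vertices of the simplices on which $c\ne0$. For real or integral $c$, $\|c\|$ is the supremum norm.

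Fix a linear order on $Y$. Let $f,g:Y\to Y$ be maps at bounded distance from the identity such that $f(\sigma)\cup g(\sigma)\in P_s$ for all $\sigma\in P_r$. For a cocycle $c\in C^k_s(G)$ the *prism formula* gives $g^*c-f^*c=\delta b$ on $P_r$, where
$$b(y_0,\dots,y_{k-1})=\sum_i(-1)^ic(fy_0,\dots,fy_i,gy_i,\dots,gy_{k-1}),\qquad y_0<\dots<y_{k-1}.$$
For real or integral cochains, $\|b\|\le k\|c\|$.

**Lemma 1.1.** *Fix $o\in Y$ and let $c\in C_s^k(G)$ be a cocycle, $k\ge1$. Then $c=c'+\delta b$ on $P_{s/4}$, where $\operatorname{supp}b\subset\operatorname{supp}c$ and $\operatorname{supp}c'\subset N_{s/4}(\operatorname{supp}c)\setminus B_{s/4}(o)$.*

*Proof.* Put $b(y_1,\dots,y_k)=c(o,y_1,\dots,y_k)$ on simplices contained in $B_{s/2}(o)$, and $b=0$ elsewhere. Then $c-\delta b$ vanishes on all simplices contained in $B_{s/2}(o)$. ∎

**Asymptotic dimension.** An *$(n,R)$-labeling* of $Y$ is a surjection $\lambda$ from $Y$ to a set of labels, with uniformly bounded fibers, that takes at most $n+1$ values on each set of diameter at most $R$. Its *mesh* is the supremum of the diameters of the fibers. One has $\operatorname{asdim}Y\le n$ if and only if $(n,R)$-labelings exist for all $R$ [BD2]. The sets $\lambda(\sigma)$, $\sigma\in P_R$, form a locally finite complex $N(\lambda)$ of dimension at most $n$, called the *nerve*.

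Give the nerve the $\ell^1$-metric in barycentric coordinates. Define $p_\lambda:Y\to N(\lambda)$ by normalizing the functions
$$\max\{0,\,1-4d(y,\lambda^{-1}v)/R\}.$$
Their sum is at least $1$, and at most $n+1$ of them are nonzero at any point. Hence $p_\lambda$ is $16(n+1)/R$-Lipschitz.

For an oriented $n$-simplex $\Delta$ of the nerve let $1_\Delta$ be its indicator cocycle, and put
$$U_\Delta=\{y\mid \Delta\subset\lambda(B_{R/3}(y))\}.$$
This set is finite. By the bound on the number of labels, all labels on $N_{R/3}(U_\Delta)$ belong to $\Delta$, and the sets $U_\Delta$ for different $\Delta$ are more than $R/3$ apart.

**Lemma 1.2.** *Let $n\ge1$ and $t\le R/12$. On $P_t$ we have $\lambda^*1_\Delta=\omega+\delta\eta$, where $\omega$ is a real cocycle and*
$$\|\omega\|\le16(n+1)t/R,\qquad\|\eta\|\le n.$$
*The cochains $\lambda^*1_\Delta$, $\omega$ and $\eta$ are supported in $U_\Delta$.*

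*Proof.* Write $p=p_\lambda$. Regard real chains of the nerve as elements of the exterior algebra on the labels. For $\sigma\in P_t$, all the points $p(y)$ and $\lambda(y)$, $y\in\sigma$, lie in the simplex $\lambda(N_{R/4}(\sigma))$. Therefore
$$(y_0,\dots,y_k)\mapsto p(y_0)\wedge\dots\wedge p(y_k)$$
is a chain map to the nerve, and the prism formula gives a chain homotopy between it and $\lambda$. Evaluate $1_\Delta$ on this map and on this homotopy to get $\omega$ and $\eta$.

Each value of $\eta$ is a signed sum of $n$ determinants whose rows have $\ell^1$-norm at most $1$. Each value of $\omega$ is one such determinant, in which two rows differ by at most $16(n+1)t/R$. If any of these determinants is nonzero on $\sigma$, then $\Delta\subset\lambda(N_{R/4}(\sigma))$, so $\sigma\subset U_\Delta$. ∎

**Coarse cohomological dimension.** For $A\subset Y$, Roe's coarse cohomology $HX^*(Y,A)$ is the cohomology of $\varprojlim_r C^*_c(P_r(Y),P_r(A);\mathbf Z)$ [Ro]. It fits into the exact sequence
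$$0\to{\varprojlim}^1H^{k}_c(P_r(Y),P_r(A))\to HX^{k+1}(Y,A)\to\varprojlim H_c^{k+1}(P_r(Y),P_r(A))\to0.$$
Following [Dr], put
$$\operatorname{X\text{-}dim}Y=\sup\{k\mid HX^k(Y,A)\ne0\text{ for some }A\subset Y\}-1.$$
If $Y$ is unbounded, then $\operatorname{X\text{-}dim}Y\ge0$. Indeed, $HX^1(A)\neq0$ for a sufficiently sparse infinite $A\subset Y$, and hence $HX^1(Y)\ne0$ or $HX^2(Y,A)\ne0$.

We shall work with the following vanishing condition, where $d\ge0$.

$(V_d)$ *For all $k>d$ and $r$ there is $s\ge r$ such that every cocycle $c\in C^k_s(\mathbf Z)$ equals $\delta b$ on $P_r$ for some $b\in C_r^{k-1}(\mathbf Z)$ with $\operatorname{supp}b\subset N_s(\operatorname{supp}c)$.*

For a finite set $U\subset Y$ let $C_r(U)$ be the complex of integral cochains on $P_r$ that vanish on the simplices disjoint from $U$. Its terms are free of finite rank, and its elements are supported in $N_r(U)$.

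**Proposition 1.3.** *Condition $(V_d)$ holds if $\operatorname{X\text{-}dim}Y\le d$. It also holds if $Y=\Gamma$ is a countable group with $cd\,\Gamma\le d$.*

*Proof.* Suppose that $(V_d)$ fails for some $k>d$ and $r$. By Lemma 1.1 there are numbers $s_j\to\infty$ and cocycles $c_j\in C^k_{s_j}(\mathbf Z)$ whose supports $U_j$ tend to infinity, such that $c_j$ is not a coboundary in $C_r(U_j)$. Pass to a subsequence in which the $U_j$ are more than $r$ apart, and put $A=Y\setminus\bigcup U_j$. Then
$$H^k_c(P_r(Y),P_r(A))=\bigoplus_jH^k(C_r(U_j)).$$
The image of $H^k_c(P_t(Y),P_t(A))$ has nonzero projection to the $j$-th summand when $t=s_j$. When $t\ge\operatorname{diam}N_r(U_j)$ this projection is zero, because it factors through the $k$-th cohomology of the full simplex on $N_r(U_j)$ relative to a possibly empty face.

So the Mittag-Leffler condition fails. For a tower of countable groups this implies $\varprojlim^1\ne0$ [G]. Therefore $\operatorname{X\text{-}dim}Y\ge k>d$.

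For a group, let $B_*$ be the homogeneous standard resolution of $\mathbf Z$ and let $Q_*$ be a projective resolution of length $d$. Choose equivariant chain maps $f:B_*\to Q_*$ and $g:Q_*\to B_*$, and an equivariant $D$ with $1-gf=\partial D+D\partial$. In each degree there are finitely many orbits of tuples of diameter at most $r$, so $D$ moves such tuples a bounded distance. Since $gf=0$ in degree $k>d$, for large $s$ we may take $b=c\circ D$, evaluated on increasing tuples. ∎

**Proposition 1.4.** *Condition $(V_d)$ implies the same statement with coefficients in $\mathbf T$.*

*Proof.* Apply $(V_d)$ twice, in degrees $k$ and $k+1$. We obtain $s_2\ge s_1\ge r$ such that, for every finite $U$, both maps
$$C_{s_2}(U)\to C_{s_1}(N_{2s_2}(U))\to C_r(N_{2s_1+2s_2}(U))$$
vanish on $H^k$ and $H^{k+1}$. By naturality of the sequence
$$0\to H^k(C)\otimes\mathbf T\to H^k(C\otimes\mathbf T)\to\operatorname{Tor}(H^{k+1}(C),\mathbf T)\to0,$$
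their composition vanishes on $H^k(C_{s_2}(U)\otimes\mathbf T)$. Take $U=\operatorname{supp}c$. ∎

## §2 An upper bound for asdim

We begin by showing that in the top degree coboundaries can be found with a linear bound.

**Lemma 2.1.** *Suppose that $\operatorname{asdim}Y\le n$ and that $(V_{n-1})$ holds. Let $G=\mathbf Z$ or $\mathbf R$. For every $r$ there are $s\ge r$ and $C$ such that every cocycle $c\in C^n_s(G)$ equals $\delta b$ on $P_r$, where $b\in C_r^{n-1}(G)$, $\|b\|\le C\|c\|$ and $\operatorname{supp}b\subset N_s(\operatorname{supp}c)$.*

*Proof.* Let $r_1$ be given by $(V_{n-1})$ for $r$ and $k=n$. Take an $(n,r_1)$-labeling $\mu$ of mesh $D$. Choose points $y_v\in\mu^{-1}(v)$ and put $\pi(y)=y_{\mu(y)}$. Let $s\ge r_1+2D$. By the prism formula it suffices to treat
$$\pi^*c=\sum_\Delta c(y_\Delta)\,\mu^*1_\Delta,$$
where $\Delta$ runs over the $n$-simplices of $N(\mu)$ and $y_\Delta=(y_v)_{v\in\Delta}$.

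By $(V_{n-1})$, the equation $\delta b_\Delta=\mu^*1_\Delta$ on $P_r$ has an integral solution supported in the ball of radius $D+2r_1$ around a vertex of $y_\Delta$. This is a linear system of uniformly bounded size, with coefficients and right-hand sides $0,\pm1$. There are only finitely many such systems, so the $b_\Delta$ can be chosen uniformly bounded. Their supports have bounded multiplicity. Thus $\sum c(y_\Delta)b_\Delta$ satisfies the required bounds once $s$ is enlarged. ∎

The constant in Lemma 2.1 depends on $r$. The next lemma says that a constant independent of $r$ lowers the dimension. It is a version of the quantitative obstruction theory of [Dr, §3].

**Lemma 2.2.** *Let $n\ge2$ and $\operatorname{asdim}Y\le n$. Suppose there is a constant $C$ with the following property. For every $r$ there is an $(n,R)$-labeling $\lambda$ with $R\ge12r$ such that, for each $n$-simplex $\Delta$ of its nerve, $\lambda^*1_\Delta=\delta b_\Delta$ on $P_r$, where $b_\Delta$ is integral, $\|b_\Delta\|\le C$ and $\operatorname{supp}b_\Delta\subset N_{R/12}(U_\Delta)$. Then $\operatorname{asdim}Y\le n-1$.*

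*Proof.* Let $\mu$ be an $(n,R_1)$-labeling with mesh $D$ and nerve $M$. Choosing a point in each fiber embeds $M$ in $P_r$ for $r=R_1+2D$. Take $\lambda$ and $b_\Delta$ for this $r$, and put $N=N(\lambda)$.

Call a simplex of $M$ *$\Delta$-active* if it meets $N_{R/12}(U_\Delta)$. A simplex is active for at most one $\Delta$, and in that case $\lambda$ maps it into $\Delta$. A simplex mapped onto $\Delta$ is $\Delta$-active.

We define a continuous map $g:M\to N^{(n-1)}$. It equals $\lambda$ on the $(n-2)$-skeleton and on inactive simplices. On a $\Delta$-active $(n-1)$-simplex $\tau$, change $\lambda|_\tau$ relative to $\partial\tau$ by the element $-b_\Delta(\tau)\in\pi_{n-1}(\partial\Delta)=\mathbf Z$. No change is made if this element is zero. On the boundary of a $\Delta$-active $n$-simplex $\sigma$ we obtain a map to $\partial\Delta$ of degree
$$\lambda^*1_\Delta(\sigma)-\delta b_\Delta(\sigma)=0.$$
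Extend it to a map $\sigma\to\partial\Delta$.

Order the vertices of $M$ and $N$. We make each of these choices depend only on the map of ordered vertex sets and on the values of $b_\Delta$ on the simplex and its faces. Then the restrictions of $g$ to simplices come from a finite list that depends only on $n$ and $C$.

If $x,x'\in M$ and $\|x-x'\|_1<2$, the normalized coordinatewise minimum of $x$ and $x'$ lies in the carriers of both points, within $\|x-x'\|_1$ of each. Hence there is $\epsilon=\epsilon(n,C)>0$ such that
$$\|x-x'\|_1<\epsilon\quad\Longrightarrow\quad\|g(x)-g(x')\|_1<1/n.$$

Given $R_0$, take $R_1>16(n+1)R_0/\epsilon$. Let $\nu(y)$ be a vertex at which $gp_\mu(y)$ has coordinate at least $1/n$. If $d(y,y')\le R_0$, then $\nu(y')$ is a vertex of the carrier of $gp_\mu(y)$. So $\nu$ takes at most $n$ values on each set of diameter at most $R_0$.

Finally, $\nu(y)$ lies in a common simplex of $N$ with the $\lambda$-label of a point within $D$ of $y$. Therefore the fibers of $\nu$ are uniformly bounded, and $\nu$ is an $(n-1,R_0)$-labeling. ∎

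For $d\ge1$ we consider a second condition. It says that circle-valued cocycles can be made small.

$(S_d)$ *For every $r$ there is $s\ge r$ such that every cocycle $c\in C^d_s(\mathbf T)$ can be written on $P_r$ as $c=\delta\theta+(u\bmod1)$. Here $\theta\in C^{d-1}_r(\mathbf T)$ and $u\in C^d_r(\mathbf R)$ are supported in $N_s(\operatorname{supp}c)$, and $\|u\|<1/(d+2)$.*

**Proposition 2.3.** *Let $n\ge2$ and $\operatorname{asdim}Y\le n$. If $(V_{n-1})$ and $(S_{n-1})$ hold, then $\operatorname{asdim}Y\le n-1$.*

*Proof.* Given $r$, take $s_1$ from $(S_{n-1})$. Apply Lemma 2.1 at the scale $s_1$ to get constants $s_2$ and $C_2$. Let $\lambda$ be an $(n,R)$-labeling with
$$R\ge\max\{12(s_1+s_2),\ 16(n+1)s_2C_2\}.$$
Write $\lambda^*1_\Delta=\omega+\delta\eta$ on $P_{s_2}$ as in Lemma 1.2. By Lemma 2.1, $\omega=\delta\beta$ on $P_{s_1}$ with $\|\beta\|\le1$. Thus $\xi=\eta+\beta$ satisfies
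$$\delta\xi=\lambda^*1_\Delta,\qquad\|\xi\|\le n+1.$$

Since $\delta\xi$ is integral, $\xi\bmod1$ is a cocycle on $P_{s_1}$. Apply $(S_{n-1})$ to it, and lift the values of $\theta$ to $[-\frac12,\frac12)$. On $P_r$ we get
$$\xi=\delta\theta+u+b_\Delta$$
with $b_\Delta$ integral. The cochain $\delta u=\lambda^*1_\Delta-\delta b_\Delta$ is integral and has norm less than $1$, so it is zero. Moreover, $\|b_\Delta\|\le2n+2$ and $\operatorname{supp}b_\Delta\subset N_{s_1+s_2}(U_\Delta)$. Now apply Lemma 2.2. ∎

**Theorem 2.4.** *If $\operatorname{asdim}Y<\infty$ and $(V_d)$ holds, then $\operatorname{asdim}Y\le d+1$.*

*Proof.* Suppose that $n=\operatorname{asdim}Y\ge d+2$. Then $(V_{n-1})$ holds. Since $n-1>d$, Proposition 1.4 gives $(S_{n-1})$ with $u=0$. This contradicts Proposition 2.3. ∎

## §3 Dimension of the product with the line

DEFINITION. A *shift* on $Y$ consists of a function $h:Y\to\mathbf R$ and maps $\varphi_t:Y\to Y$, $t=0,1,2,\dots$, with $\varphi_0=\mathrm{id}$, such that the following hold for some integer $a$.

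1. For each $r$ there is $r'\geq r$ such that $d(x,y)\le r$ implies $|h(x)-h(y)|\le r'$ and $d(\varphi_tx,\varphi_ty)\le r'$ for all $t$.
2. $d(\varphi_ty,\varphi_{t+1}y)\le a$ for all $t$ and $y$.
3. For each $t$, $|h(\varphi_ty)-h(y)+t|\le a$ for all but finitely many $y$.

Put $r^+=r'+2a$. Summing the prisms between consecutive maps, we see that for every cocycle $c$ on $P_{r^+}$
$$c-\varphi_t^*c=\delta b\ \text{ on }P_r,\qquad\operatorname{supp}b\subset N_{at}(\operatorname{supp}c).\tag{$*$}$$
The scale $r^+$ does not depend on $t$.

**Theorem 3.1.** *Suppose that $Y$ admits a shift, that $\operatorname{asdim}Y<\infty$, and that $(V_d)$ holds with $d\ge1$. Then $\operatorname{asdim}Y\le d$.*

*Proof.* By Theorem 2.4, $\operatorname{asdim}Y\le d+1$. By Proposition 2.3 it suffices to verify $(S_d)$. Fix $r$.

There are $r_1$ and $C$ such that every cocycle in $C^d_{r_1}(\mathbf T)$ lifts on $P_{r^+}$ to a real *cocycle* of norm at most $C$, supported within $2r_1$ of the original support. To see this, lift its values to $[-\frac12,\frac12)$. The coboundary of the lift is an integral $(d+1)$-cocycle of norm at most $d+2$. Subtract the integral primitive given by Lemma 2.1.

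Put $r_2=r_1^+$. Let $r_3$ be given by Proposition 1.4 for $r_2$ in degree $d+1$. Let $\ell$ be a large integer, to be chosen below. The constants $w_1,w_2,w_3$ that appear will not depend on $\ell$.

Let $c\in C^d_s(\mathbf T)$ be a cocycle. All cochains constructed below lie within a distance of $\operatorname{supp}c$ that depends only on $r$ and $\ell$. We choose $s$ last. By Lemma 1.1 we may therefore assume that they avoid the exceptional sets in (3) for all $t\le\ell+a$.

First we cut $c$ into pieces. For $i\in\mathbf Z$ let $c_i$ equal $c$ on the simplices whose first vertex has $h\ge i\ell$, and zero elsewhere. On $P_{r_3}$ the cocycle $\delta c_i$ is supported where $|h-i\ell|\le r_3'$. By Proposition 1.4, $\delta c_i=\delta e_i$ on $P_{r_2}$, with $e_i$ supported near $\operatorname{supp}c$ and in the region $|h-i\ell|\le w_1=2r_3'$. Thus on $P_{r_2}$ the cocycle $c$ is the finite sum of the cocycles
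$$z_i=(c_i-e_i)-(c_{i+1}-e_{i+1}),$$
and $z_i$ is supported where $i\ell-w_1\le h\le(i+1)\ell+w_1$.

Next we concentrate $c$ near the levels $h\in\ell\mathbf Z$. By $(*)$, $z_i-\varphi^*_{\ell+a}z_i=\delta b_i$ on $P_{r_1}$. Let $b$ equal $b_i$ on the simplices whose first vertex has $i\ell\le h<(i+1)\ell$. On a simplex that lies in the region $i\ell+w_1<h<(i+1)\ell-w_1$ we have
$$c=z_i,\qquad \delta b=\delta b_i,\qquad\varphi^*_{\ell+a}z_i=0.$$
Hence $c-\delta b$ is supported where $\operatorname{dist}(h,\ell\mathbf Z)\le w_2=w_1+r_1'$. Lift it to a real cocycle $\tilde c$ on $P_{r^+}$ with $\|\tilde c\|\le C$. This lift is supported where $\operatorname{dist}(h,\ell\mathbf Z)\le w_3=w_2+(2r_1)'$.

Finally we average. Take integers $m>2(w_3+a)$ and $q>C(d+2)$, and put $\ell=qm$. By (3) the cochains $\varphi^*_{jm}\tilde c$, $0\le j<q$, have disjoint supports on $P_r$. Their average $u$ has norm at most $C/q<1/(d+2)$. By $(*)$ it is cohomologous to $\tilde c$, with the required control of supports. Reduction modulo $1$ gives $(S_d)$. ∎

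**Proposition 3.2.** *If $Y$ satisfies $(V_d)$, then $Y\times\mathbf Z$ satisfies $(V_{d+1})$.*

*Proof.* Use the maximum metric. Fix an integer $r\geq1$ and $k>d+1$. Put $T_j=Y\times[jr,(j+1)r)$ and $S_j=T_j\cup T_{j+1}$. Each simplex of $P_r(Y\times\mathbf Z)$ lies in some $S_j$. These slabs satisfy $(V_d)$ uniformly in $j$, by the prism formula applied to their projections onto a copy of $Y$.

Let $r_1$ be the constant of $(V_d)$ for $T_j$, at scale $r$ and in degree $k-1$. Let $c$ be a $k$-cocycle at a sufficiently large scale. Then $c=\delta b_j$ on $P_{r_1}(S_j)$, and consequently $b_j-b_{j-1}=\delta a_j$ on $P_r(T_j)$. Extend $a_j$ by zero to $P_r(S_j)$. The cochains $b_j-\delta a_j$ agree on overlaps. Together they give a primitive of $c$ on $P_r(Y\times\mathbf Z)$, supported within a uniformly bounded distance of $\operatorname{supp}c$. ∎

**Theorem 3.3.** *Let $Y$ be an unbounded metric space of bounded geometry with $\operatorname{asdim}Y<\infty$. Then*
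$$\operatorname{X\text{-}dim}Y\le\operatorname{asdim}Y\le\operatorname{X\text{-}dim}Y+1,$$
*and $\operatorname{asdim}(Y\times\mathbf R^k)=\operatorname{X\text{-}dim}Y+k$ for every $k\ge1$.*

*Proof.* The lower bounds follow from the inequalities $\operatorname{X\text{-}dim}\le\operatorname{asdim}$ and $\operatorname{X\text{-}dim}(Y\times\mathbf R)\ge\operatorname{X\text{-}dim}Y+1$ of [Dr, Propositions 4.1 and 4.2].

Put $d=\operatorname{X\text{-}dim}Y$. Proposition 1.3 and Theorem 2.4 give $\operatorname{asdim}Y\le d+1$. The space $Y\times\mathbf Z^k$ has finite asymptotic dimension and satisfies $(V_{d+k})$ by Proposition 3.2. Translation in the last coordinate is a shift, so Theorem 3.1 applies. ∎

REMARK. The inequality $\operatorname{asdim}(Y\times\mathbf R)\le\operatorname{X\text{-}dim}Y+1$ is invoked without proof in the second half of the proof of [Dr, Proposition 4.2]. We have used only the first half.

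## §4 Applications to discrete groups

As in [Dr], a group is of type VFP if some subgroup of finite index has a finitely dominated classifying space. For such groups $vcd\,\Gamma\le\operatorname{asdim}\Gamma$ [Dr, Corollary 4.11].

**Theorem 4.1.** *If $\Gamma$ is a countable group with $\operatorname{asdim}\Gamma<\infty$, then $\operatorname{asdim}(\Gamma\times\mathbf Z)\le vcd\,\Gamma+1$. If $\Gamma$ is also of type VFP, then*
$$vcd\,\Gamma\le\operatorname{asdim}\Gamma\le vcd\,\Gamma+1=\operatorname{asdim}(\Gamma\times\mathbf Z).$$

*Proof.* Pass to a subgroup of finite index and apply Propositions 1.3 and 3.2 and Theorem 3.1. For the lower bounds, note that $\Gamma\times\mathbf Z$ is of type VFP if $\Gamma$ is, and that $vcd(\Gamma\times\mathbf Z)=vcd\,\Gamma+1$. ∎

**Theorem 4.2.** *Suppose that $\operatorname{asdim}\Gamma$ and $vcd\,\Gamma$ are finite. Then they are equal in each of the following cases:*

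1. *$\Gamma$ acts properly and cocompactly by isometries on a proper CAT(0) space;*
2. *$\Gamma$ is automatic;*
3. *$\Gamma$ is a finitely presented Poincaré duality group.*

*Proof.* These groups are finitely presented and of type $FP_\infty$, hence of type VFP. Each class is closed under passing to subgroups of finite index. So we may assume that $cd\,\Gamma=d$ with $1\le d<\infty$, and we must prove that $\operatorname{asdim}\Gamma\le d$.

(1) Let $h$ be the distance from a base point. Let $\varphi_t$ move each point a distance $t$ towards the base point, stopping if it arrives. By convexity of the metric all $\varphi_t$ are $3$-Lipschitz. Transferring these maps to $\Gamma$ by the orbit map gives a shift, and Theorem 3.1 applies.

(2) Choose an automatic structure with unique normal forms [E]. Let $h(\gamma)$ be the length of the normal form of $\gamma$. Let $\varphi_t(\gamma)$ be the element represented by its prefix of length $\max\{h(\gamma)-t,0\}$. Normal forms of adjacent elements fellow travel and have boundedly different lengths [E, §2.3]. This gives condition (1) for a shift, and condition (2) is clear. A prefix of a normal form can be completed to a normal form by boundedly many letters, which gives condition (3). Again Theorem 3.1 applies.

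(3) By Theorem 2.4 and Proposition 2.3 it suffices to verify $(S_d)$. Take $Q_*,f,g$ as in the proof of Proposition 1.3, with $Q_*$ finitely generated. Put $Q^k=\operatorname{Hom}_\Gamma(Q_k,\mathbf Z\Gamma)$. Realize these modules as direct summands of free modules of finite rank. Their elements then have finite supports in $\Gamma$, and any homomorphism between them moves supports a bounded distance.

Let $e\in Q^d$ represent a generator of $H^d(\Gamma;\mathbf Z\Gamma)\cong\mathbf Z$. Let $e_\gamma$ be its translate by $\gamma$, with the sign that makes it cohomologous to $e$. The surjection $\mathbf Z\Gamma\oplus Q^{d-1}\to Q^d$ given by $e$ and $\delta$ splits. Thus, for a cocycle $c\in C_s^d(\mathbf T)$ with $s$ large, $c\circ g$ is cohomologous to a finite sum $\sum t_\gamma e_\gamma$ with $t_\gamma\in\mathbf T$, with uniform control of supports.

Partition $\Gamma$ into uniformly bounded sets with at least $q$ elements each. In each set add up the $t_\gamma$, lift the sum to $[0,1)$, and distribute it equally. By equivariance, $e_\gamma-e_{\gamma'}$ has a primitive supported within a distance of $\gamma$ that depends only on $d(\gamma,\gamma')$. So $c\circ g$ is cohomologous, again with control of supports, to the reduction of $\sum t'_\gamma e_\gamma$, where $0\le t'_\gamma\le1/q$.

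On $P_r$ the homotopy $D$ makes $c$ cohomologous to $c\circ g\circ f$. The cochain $u=\sum t'_\gamma\, e_\gamma\circ f$ has norm at most $C(r)/q$ there. Taking $q$ large gives $(S_d)$. ∎

**Corollary 4.3.**

1. *The mapping class group of a closed orientable surface with finitely many punctures satisfies $\operatorname{asdim}=vcd$. For a closed surface of genus $g\ge2$ this number is $4g-5$.*
2. *Every finitely generated Coxeter group satisfies $\operatorname{asdim}=vcd$.*
3. *The fundamental group of a closed aspherical $n$-manifold has asymptotic dimension $n$ or $\infty$.*

*Proof.* Mapping class groups are automatic [Mo] and have finite asymptotic dimension [BBF]. Their $vcd$ is computed in [Ha]. Coxeter groups are CAT(0) groups of finite $vcd$ [Da] and have finite asymptotic dimension [DJ]. The last statement follows from Theorem 4.2(3). ∎

## §5 A counterexample to Morita's formula for groups

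Fix $d\ge2$. If $\operatorname{asdim}\Gamma\le d$, then integral $d$-classes of arbitrarily small real norm detect every nonzero locally finite $d$-cycle. A small class must vanish on a summable cycle on which its value is an integer. We produce summable cycles from a homology that doubles the size of a sphere and divides its coefficient by $2^d+1$. We then enlarge the group so that the relevant values become integers.

**Small classes.** Let $B$ be a finite aspherical simplicial complex of dimension $d$, with fundamental group $\Gamma$ and universal cover $X$. For $\kappa\in H^d_c(X;\mathbf Z)$ let $\|\kappa\|$ be the infimum of the supremum norms of its finitely supported *real* representatives.

**Lemma 5.1.** *Suppose that $\operatorname{asdim}\Gamma\le d$. For every nonzero locally finite $d$-cycle $z$ in $X$ and every $\epsilon>0$ there is $\kappa\in H^d_c(X;\mathbf Z)$ with $\|\kappa\|<\epsilon$ and $\kappa(z)\ne0$.*

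*Proof.* A $(d,R)$-labeling of the vertices, $R\geq 12$, gives a proper simplicial map $\lambda:X\to N(\lambda)$. Since $X$ is uniformly contractible, $\lambda$ has a proper left homotopy inverse. Since $X$ has no $(d+1)$-simplices, the locally finite homology class of $z$ is nonzero. Hence $\lambda_*z$ has a nonzero coefficient at some $d$-simplex $\Delta$. By Lemma 1.2 the class $\kappa=[\lambda^*1_\Delta]$ has norm at most $16(d+1)/R$. ∎

**Bestvina–Brady groups.** For a flag complex $L$ let $A_L$ be its right-angled Artin group. Its Salvetti complex is aspherical, and full subcomplexes of $L$ give subgroups of $A_L$. Let $X_L$ be the universal cover of the Salvetti complex. The homomorphism $A_L\to\mathbf Z$ sending all generators to $1$ has kernel $H_L$ and defines a height function $h:X_L\to\mathbf R$. A subscript $J\subset\mathbf R$ will denote the part of a space with heights in $J$.

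Let $g$ be a vertex of $X_L$ of height $n>0$. Its *pyramid* consists of the points
$$gv_0^{-t_0}\cdots v_k^{-t_k},\qquad \{v_0,\dots,v_k\}\in L,\quad t_i\ge0,\quad\sum t_i\le n.$$
For $n<0$ use positive exponents and $|n|$. The base of the pyramid is a copy of $L$ in $X_{L,0}$, called the *shadow* of $g$. It defines a chain map $\operatorname{sh}_g:C_*(L)\to C_*(X_{L,0})$. The image of a $k$-simplex has $\ell^1$-norm $O(|n|^k)$.

We use the Morse lemma of [BB] in the following form. Let $J$ be a closed interval with integer endpoints, and let $J'$ be obtained by extending it one unit at one end. Then $X_{L,J'}$ deformation retracts, $H_L$-equivariantly, onto the union of $X_{L,J}$ with one cone on $L$ for each new vertex. These cones are the unit pyramids directed towards $J$.

Let $O$ be the $(d-1)$-sphere triangulated as the join of the pairs $\{a_i,b_i\}$, $1\le i\le d$. Then $A_O=\prod_iF(a_i,b_i)$. Put $H=H_O$. The elements $a_ib_i^{-1}$ generate a subgroup $\Theta\cong\mathbf Z^d$ of $H$.

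Put $m=2^d+1$. Choose a finite $d$-dimensional flag complex $L$ containing $O$ and a disjoint copy $O'$ as full subcomplexes, such that $O\subset L$ is a homotopy equivalence and
$$[O']=m[O]\quad\text{in }H_{d-1}(L).$$
To obtain $L$, take the simplicial mapping cylinder of a map of degree $m$ from a subdivision of $O'$ to $O$. Attach a triangulated collar joining that subdivision to $O'$. Then subdivide barycentrically relative to $O\sqcup O'$, which makes the complex flag and these subcomplexes full.

The Morse lemma remains valid for $X_L$ with cones on $O$ in place of cones on $L$. Since $X_L$ is contractible, it follows that $X_{L,0}$ is $(d-2)$-connected and that the cycles $\operatorname{sh}_g[O]$ generate $H_{d-1}(X_{L,0})$.

Put $E=X_O/H$ and $V=X_L/H_L$. Both spaces are aspherical and have one vertex at each integer height. Consider three injective homomorphisms $A_O\to A_L$:

- $\iota$, induced by $O\cong O'\subset L$;
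- $\mu$, which sends every generator $v\in O$ to $v^2$;
- $\alpha$, given by $\alpha(g)=a_1\mu(g)a_1^{-1}$.

They send $H$ into $H_L$. They are realized by equivariant maps $X_O\to X_L$, namely the inclusion, the dilation by $2$, and this dilation followed by left multiplication by $a_1$. We keep the names $\iota,\mu,\alpha$ for the induced maps $E\to V$. They send height $h$ to $h$, $2h$ and $2h+1$, respectively.

Let $K=V\cup E\times[0,1]$, with the two ends of the cylinder attached by $\iota$ and $\mu$. This space is aspherical, and $G=\pi_1K$ is an HNN extension of $H_L$. It contains the finite $d$-complex
$$K'=V_0\cup E_0\times[0,1].$$
The homomorphism $\pi_1K'\to G$ is onto. Let $\widehat K'$ be the corresponding $G$-cover. It contains $X_{L,0}$.

**Proposition 5.2.** *Every finite $(d-1)$-cycle in $X_{L,0}$ bounds a real $\ell^1$-chain in $\widehat K'$.*

*Proof.* It suffices to consider $\rho_0=\operatorname{sh}_g[O]$, where $g$ has height $n\ne0$. The cycle $m\rho_0-\operatorname{sh}_g[O']$ bounds the shadow of a fixed $d$-chain of $L$, which has norm $O(|n|^d)$.

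After a translation by $H_L$ we have $g=\iota(g')$ with $g'\in A_O$. The cylinder over $\operatorname{sh}_{g'}[O]$ has norm $O(|n|^{d-1})$. It joins $\operatorname{sh}_g[O']$ to a $G$-translate $\rho_1$ of $\operatorname{sh}_{\mu(g')}[O]$, and the vertex $\mu(g')$ has height $2n$.

Iterating, we obtain cycles $\rho_j$ and chains $y_j$ with
$$m\rho_j-\rho_{j+1}=\partial y_j,\qquad\|\rho_j\|_1+\|y_j\|_1\le C(2^j|n|)^d.$$
Since $m>2^d$, the series $\sum_{j\ge0}m^{-j-1}y_j$ converges in $\ell^1$ and has boundary $\rho_0$. ∎

**Construction of the group.** We enlarge $K$ in three steps.

*Step 1.* Choose a finite $d$-dimensional flag complex $F$ and a cellular homotopy equivalence $F\to K'$. Let $\Lambda$ be the flag complex with vertices $(v,i)$, where $v$ is a vertex of $F$ and $1\le i\le d$. Join $(v,i)$ to $(v',j)$ when $i\ne j$ and $v,v'$ are equal or adjacent.

Remove a small open cone neighborhood of the vertex from the Salvetti complex of $\Lambda$. The frontier is the link of the vertex, and it maps simplicially to $F$ by $(v,i)^\pm\mapsto v$. Attach what remains to $F$ by this map. The result is a finite $d$-complex $W\supset F$.

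For a simplex $\tau$ of $F$, let $W_\tau\subset W$ consist of $\tau$ and the cells that involve only generators $(v,i)$ with $v\in\tau$. Collapsing $\tau$ is a homotopy equivalence from $W_\tau$ to a product of $d$ roses, each with $\dim\tau+1$ petals. Since simplices are contractible, induction over cells gives a retraction $W\to F$ that takes each $W_\tau$ into $\tau$.

Put $Z_1=K\cup_FW$. It retracts onto $K$. Pull back the universal cover $\widetilde K$ by this retraction, and collapse the contractible subspace $\widetilde K$ in the resulting cover of $Z_1$. We obtain the Salvetti complex of $\widehat\Lambda$, which is built from the $G$-cover $\widehat F$ of $F$ in the same way as $\Lambda$ is built from $F$. Here we use that a cover of a flag complex is flag. Therefore $Z_1$ is aspherical,
$$\pi_1Z_1=A_{\widehat\Lambda}\rtimes G,$$
and each map $W_\tau\to Z_1$ is $\pi_1$-injective.

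*Step 2.* Choose a finite connected graph $\Omega$ with even first Betti number that contains disjoint roses $\Omega_\tau$ with $d+1$ petals, one for each $d$-simplex $\tau$ of $F$. Attach $\Omega^d$ to $Z_1$ by cellular homotopy equivalences $\Omega_\tau^d\to W_\tau$, and call the result $Z_2$. It is homotopy equivalent to a graph of aspherical spaces with $\pi_1$-injective edge maps. So $Z_2$ is aspherical, and $Z_1$ and $\Omega^d$ are $\pi_1$-injective in it.

*Step 3.* The graph $\Omega$ is homotopy equivalent to a compact orientable surface $\Sigma$ with one boundary circle. Let $w\in\pi_1\Sigma$ represent that circle, and choose $w'$ not commuting with $w$. Define $\beta:A_O\to(\pi_1\Sigma)^d$ by sending $a_i$ to $ww'$ and $b_i$ to $w'$ in the $i$-th factor. This homomorphism is injective, and $\beta(\Theta)$ is the fundamental group of the torus $(\partial\Sigma)^d$.

Realize $\beta|_H$ by a map $\beta:E\to\Omega^d$. Define
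$$Z=Z_2\cup E\times[0,1],\qquad\Gamma=\pi_1Z,$$
where the ends of the new cylinder are attached by $\alpha$ and $\beta$. The space $Z$ is aspherical, and
$$\Gamma=\langle\pi_1Z_2,\ t\mid t\alpha(g)t^{-1}=\beta(g),\ g\in H\rangle.$$

**Proposition 5.3.** *The group $\Gamma$ has finite asymptotic dimension and a finite $d$-dimensional classifying space. Its cohomological dimension is $d$.*

*Proof.* Finiteness of asymptotic dimension is preserved by subgroups and extensions of countable groups [DS1]. It is also preserved by amalgamated products and HNN extensions of finitely generated groups [BD1].

A right-angled Artin group is a multiple HNN extension in which any given set of pairwise nonadjacent generators serves as the stable letters. The kernel of the retraction that kills these generators acts freely on the Bass–Serre tree, so it is free. Hence the group has finite asymptotic dimension whenever its graph has a finite coloring. This applies to $A_L$ and $A_{\widehat\Lambda}$. The groups $H_L$, $G$, $\pi_1Z_1$, $\pi_1Z_2$ and $\Gamma$ are finitely generated, and it follows in turn that each has finite asymptotic dimension.

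Let $J\supset[0,1]$ be a closed interval with integer endpoints. Let $J_\mu$ and $J_\alpha$ be the convex hulls of $\{n\in\mathbf Z\mid2n\in J\}$ and $\{n\in\mathbf Z\mid2n+1\in J\}$. Define $Z(J)\subset Z$ by replacing $V$ with $V_J$, the first cylinder with $E_{J_\mu}\times[0,1]$, and the second cylinder with $E_{J_\alpha}\times[0,1]$. These subspaces exhaust $Z$.

Extend $J$ by one unit to $J'$, with new endpoint $j$. Then $j=2n$ or $j=2n+1$ with $n\ne0$. Exactly one of the two cylinders grows, by acquiring the vertex of $E$ at height $n$. The end of this cylinder attached by $\iota$ or $\beta$ still maps into $Z(J)$. For $\iota$ this holds because $n\in J$.

By the Morse lemma and the gluing theorem for homotopy equivalences, the inclusion
$$Z(J)\cup C_V\cup(C_E\times[0,1])\subset Z(J')$$
is a homotopy equivalence. Here $C_V\subset V$ and $C_E\subset E$ are the unit cones on $O$ at heights $j$ and $n$. Both are $d$-cells. The map $\mu$ or $\alpha$ takes the open half-size cone at the apex of $C_E$ homeomorphically onto the open cell $C_V$, and takes the rest of $C_E$ into $V_J$. Thus $C_V$ is a free face of the $(d+1)$-cell $C_E\times[0,1]$, and $Z(J)\subset Z(J')$ is a homotopy equivalence.

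Consequently $Z\simeq Z([0,1])$. The latter space is obtained from $V_{[0,1]}$ by attaching finitely many cells of dimension at most $d$. The space $V_{[0,1]}$ is homotopy equivalent to the finite $d$-complex $V_0$ with one more $d$-cell. This gives the classifying space. Since $\Gamma$ contains $\mathbf Z^d$, we have $cd\,\Gamma=d$. ∎

**The lower bound.** Fix a homotopy equivalence from $Z$ to a finite simplicial $d$-complex $B$, with universal cover $X$. Suppose that a finite connected complex $C$ maps to $Z$. A *sheet* of $C$ is a component of the induced $\Gamma$-cover of $C$. This whole cover maps properly to $X$. So a class $\kappa\in H^d_c(X;\mathbf Z)$ restricts to a compactly supported class on each sheet, and the restriction is zero on all but finitely many sheets.

Let $T$ be an oriented $d$-torus, mapped to $E$ so that its fundamental group goes isomorphically onto $\Theta$. Let $T_\alpha$ and $T_\beta$ denote its compositions with $\alpha$ and $\beta$. Their sheets are oriented copies of $\mathbf R^d$, on which $\kappa$ takes integer values. Let $\widetilde Z_2$ be a component of the preimage of $Z_2$ in the universal cover of $Z$.

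**Lemma 5.4.** *Suppose that $\kappa\in H_c^d(X;\mathbf Z)$ vanishes on every sheet of $T_\beta$ over $\widetilde Z_2$. Then $\kappa$ restricts to zero in $H^d_c(\widehat K';\mathbf Z)$ for every sheet $\widehat K'$ of $K'$ over $\widetilde Z_2$.*

*Proof.* The compactly supported cohomology of the universal cover $\widetilde\Sigma$ is concentrated in degree $1$. By duality, $H^1_c(\widetilde\Sigma,\partial\widetilde\Sigma)\cong H_1(\widetilde\Sigma)=0$. The Künneth formula therefore shows that
$$H^d_c(\widetilde\Sigma^d;\mathbf R)\to H^d_c((\partial\widetilde\Sigma)^d;\mathbf R)$$
is injective. Up to proper homotopy, the components of $(\partial\widetilde\Sigma)^d$ are sheets of $T_\beta$. So $\kappa$ is zero over $\mathbf R$ on every sheet of $\Omega^d$ over $\widetilde Z_2$. The same then holds on every sheet of $W_\tau$ over $\widetilde Z_2$, for every $d$-simplex $\tau$.

Let $\widehat F$ be the sheet of $F$ corresponding to $\widehat K'$. These two spaces are properly homotopy equivalent, so it suffices to treat $\widehat F$. Let $\widehat W$ be the sheet of $W$ containing it. Represent $\kappa$ on $\widehat W$ by a finitely supported integral cochain $k$.

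For a simplex $\sigma$ of $\widehat F$, let $\widehat W_\sigma\subset\widehat W$ be the sheet of the corresponding $W_\tau$ that contains $\sigma$. By $\pi_1$-injectivity it is properly homotopy equivalent to a product of $d$ infinite trees. Its compactly supported cohomology is free and concentrated in degree $d$. Hence its locally finite integral homology vanishes in all degrees below $d$, including degree $0$.

By induction on $\dim\sigma\le d-1$ we can thus choose locally finite integral chains $P\sigma$ in $\widehat W_\sigma$ with
$$\partial P\sigma=\sigma-P\partial\sigma.$$
For a $d$-simplex $\sigma$, the chain $\sigma-P\partial\sigma$ is a locally finite cycle in $\widehat W_\sigma$, so $k$ vanishes on it. Therefore $k=\delta b$ on $\widehat F$, where $b$ is the integral cochain $b(\sigma)=k(P\sigma)$.

It remains to see that $b$ is finitely supported. The retraction $W\to F$ is compatible with the retraction $Z_1\to K$, so it lifts to a retraction $\widehat W\to\widehat F$. This lift takes $\widehat W_\sigma$ into $\sigma$. Hence each cell of $\widehat W$ lies in only finitely many of the $\widehat W_\sigma$, and $k$ is nonzero on only finitely many of the chains $P\sigma$. ∎

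**Theorem 5.5.** *For every $d\ge2$ there is a group $\Gamma$ with a finite $d$-dimensional classifying space such that*
$$cd\,\Gamma=d,\qquad\operatorname{asdim}\Gamma=\operatorname{asdim}(\Gamma\times\mathbf Z)=d+1.$$

*Proof.* Take the group constructed above. By Proposition 5.3 and Theorem 4.1 it suffices to exclude $\operatorname{asdim}\Gamma\le d$.

Give $T$ its standard cell structure, with one $d$-cell. The pair $(V,V_0)$ is $(d-1)$-connected, so after a homotopy $T_\alpha$ maps the $(d-1)$-skeleton cellularly into $V_0$. Attach the top cell of $T$ to $K'$ by this map. We get a finite complex $K''$ mapping to $K$, through which $T_\alpha$ factors. Its sheet $\widehat K''$ is obtained from $\widehat K'$ by adding a free $G$-orbit of $d$-cells $ge$.

By Proposition 5.2 there is an $\ell^1$-chain $y$ in $\widehat K'$ such that
$$z=e-y$$
is a cycle. Choose a cellular approximation of $K''\to B$. There is a constant $C>0$ such that pulling back cochains from $X$ to any sheet of $K''$ multiplies supremum norms by at most $C$.

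Each sheet of $T_\alpha$ defines a nonzero locally finite cycle in $X$. Indeed, $X/\alpha(\Theta)$ is a classifying space for $\mathbf Z^d$, so the fundamental cycle of $T$ is nonzero there, and the cycle of a sheet is a translate of its preimage.

Suppose that $\operatorname{asdim}\Gamma\le d$. Lemma 5.1 gives an integral class $\kappa$ that is nonzero on some sheet of $T_\alpha$ and satisfies
$$C\,\|z\|_1\,\|\kappa\|<1.$$
Define the *level* of $\gamma\widetilde Z_2$, and of the sheets over it, to be the exponent sum of $t$ in $\gamma$. The class $\kappa$ is nonzero on only finitely many sheets of $T_\alpha$. Choose one of maximal level. After translating $\kappa$, we may assume that this sheet lies over $\widetilde Z_2$ and factors through $\widehat K''$.

Through the last cylinder, each sheet of $T_\beta$ over $\widetilde Z_2$ is properly homotopic to a sheet of $T_\alpha$ one level higher. So $\kappa$ vanishes on all of them. By Lemma 5.4, the restriction of $\kappa$ to $\widehat K''$ is represented by a finitely supported integral cochain $k$ that vanishes on $\widehat K'$.

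An $\ell^1$-cycle annihilates the coboundary of every finitely supported real cochain. Therefore, for all $g\in G$,
$$|k(ge)|=|k(gz)|\le C\,\|\kappa\|\,\|z\|_1<1.$$
Since $k$ is integral, $k=0$. Thus $\kappa$ vanishes on the chosen sheet of $T_\alpha$, a contradiction. ∎
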